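# The probability that x⁵ = 1 in a compact group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if the solutions of $x^5=1$ in a compact group have positive Haar measure, then they contain a coset of an open subgroup. This is the Lévai–Pyber conjecture for the exponent 5, the smallest exponent for which it was open. We also prove that the probability of $x^5=1$ is either 1 or bounded away from 1, and that a nontrivial Hughes subgroup $H_5(G)$ of a finite group has bounded index. The constants do not depend on the number of generators. The proofs use central polynomials of Engel Lie algebras and an extension of scalars in nilpotent groups. Examples and an account of earlier work close the paper.

**MSC 2020:** Primary 20P05, 22C05; Secondary 20D15, 20F40, 17B01.

**Key words:** Haar measure, probability gap, Hughes subgroup, splitting automorphism, Engel identity.

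## 1. Stating the problem

Let $G$ be a compact Hausdorff group with normalized Haar measure $\mu$, and put $X(G)=\{x\in G:x^5=1\}$.

**Question.** *If $\mu(X(G))$ is positive, must $x^5=1$ hold on a whole coset of an open subgroup? If it is close to 1, must the equation hold everywhere?*

Hofmann and Russo [9] settled the corresponding problem of positive measure for $[x,y]=1$ and proposed the study of other words. For $x^n=1$ in profinite groups, the first question is a conjecture of Lévai and Pyber [17]. Both questions have positive answers for $n=2,3$ and negative answers for $n=4$. We answer them for $n=5$.

**Theorem 1.1** (The probability gap). *There is an $\varepsilon>0$ with the following property. If $N$ is an open normal subgroup of a compact group $G$, $g\in G$, and*
$$\mu(X(G)\cap gN)>(1-\varepsilon)\mu(N),$$
*then $gN\subseteq X(G)$. In particular, $\mu(X(G))>1-\varepsilon$ implies $X(G)=G$.*

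**Theorem 1.2** (Compact groups with many elements of order 5). *For every compact group $G$, the set $X(G)$ is the union of a null set and of cosets of open normal subgroups. Hence the following conditions are equivalent:*

1. *$\mu(X(G))>0$.*
2. *$X(G)$ has nonempty interior.*
3. *$X(G)$ contains a coset of an open normal subgroup.*

**Theorem 1.3** (The Hughes index). *If $G$ is finite and $H_5(G)=\langle x:x^5\ne1\rangle$ is nontrivial, then $|G:H_5(G)|\le1/\varepsilon$.*

The difficulty lies in finite 5-groups, since groups of exponent 5 can have arbitrarily large derived length. A failure of Theorem 1.1 yields groups whose fifth power map is a polynomial of large degree on the abelianization. After extending scalars, we find a subgroup of bounded derived length on which the degree is still large. A theorem of Khukhro rules this out. The subgroup comes from a structure theorem for 4-Engel Lie algebras, proved in Section 3.

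We do not compute $\varepsilon$, and the primes $p\ge7$ remain open.

## 2. Known results and two calculations

Throughout, $k$ is the algebraic closure of $\mathbb F_5$, and *bounded* means bounded by an absolute constant. An automorphism $\varphi$ is *splitting* if $\varphi^5=1$ and $hh^\varphi\cdots h^{\varphi^4}=1$ for all $h$. If $N$ is normal and $gN\subseteq X(G)$, then $g$ induces a splitting automorphism of $N$. We use five known results.

**(A)** In a 4-Engel Lie algebra of characteristic 5, the ideal generated by one element is nilpotent of class at most 6 (Havas, Newman and Vaughan-Lee [4]).

**(B)** A soluble group of derived length $\ell$ with a splitting automorphism is nilpotent, of class bounded in terms of $\ell$ (Khukhro [12]).

**(C)** A finite group with a splitting automorphism is nilpotent (Hughes and Thompson [10], Kegel [11]).

**(D)** A Lie ring with a fixed-point-free automorphism of order 5 is nilpotent of bounded class (Higman [7]).

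**(E)** There is an $\eta>0$ such that, for every sufficiently large nonabelian finite simple group $S$, each coset of $S$ in $\operatorname{Aut}S$ contains at most $|S|^{1-\eta}$ solutions of $x^5=1$ (Larsen and Shalev [16, Section 4]).

The proof of (A) uses a computer, and that of (E) uses the classification of finite simple groups. The next argument goes back to Higgins [6].

**Lemma 2.1.** *Let $L$ be a Lie algebra over $k$, and let $R$ be its enveloping algebra modulo the ideal generated by all $x^4$, $x\in L$.*

(i) *The augmentation ideal of $R$ is spanned by the elements $x,x^2,x^3$ with $x\in L$.*

(ii) *If $L/I$ has derived length at most $\ell$, then every product of at least $4^\ell$ elements of $L$ lies in $IR$.*

**Proof.** Linearize $x^4=0$. As $4!\neq0$, a product of four elements is a combination of shorter products, each containing a commutator. Products of at most three elements can be symmetrized modulo shorter ones. This gives (i). For an ideal $J$ it also gives $(JR)^4\subseteq[J,J]R$, since $JR=RJ$. Now (ii) follows by induction. ∎

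For operators $x,y$, we write $a^ib^j$ for $x^iyx^j$ and put $\sigma_j=\sum_i a^ib^{j-i}$. In a Lie algebra of operators satisfying $x^4=0$ we have $a^4=b^4=\sigma_3=0$. If it satisfies $x^3=0$, then $a^3=b^3=\sigma_2=0$, so every monomial of degree 4 in $a,b$ vanishes. Put
$$e^x=1+x+\frac{x^2}2+\frac{x^3}6,\qquad w(x,y)=x^2yx^2,\qquad \omega(x,y)=e^{-x}\frac{d}{dt}e^{x+ty}\Big|_{t=0}.$$

**Lemma 2.2.** *In a Lie algebra of operators satisfying $x^4=0$,*
$$\omega(x,y)=\sum_{j=0}^3\frac{(-\operatorname{ad}x)^jy}{(j+1)!}+\frac{w(x,y)}{12}-\frac{[x,w(x,y)]}{72}.$$

**Proof.** Expand $(1-a+a^2/2-a^3/6)(1+\sigma_1/2+\sigma_2/6)$. Modulo $\sigma_3$, the terms of degree at most 3 give the sum. The remaining terms are $a^2b^2/12$ and $-a^3b^2/36$, and $a^3b^2=-a^2b^3$. ∎

## 3. Engel algebras of characteristic 5

Let $\mathfrak F$ be the free 4-Engel Lie algebra of countable rank over $k$. A *T-ideal* is an ideal stable under all endomorphisms. We call a nonzero quotient $L$ of $\mathfrak F$ by a T-ideal *prime* if $[I,J]\ne0$ for all nonzero T-ideals $I,J$ of $L$.

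Since $k$ is infinite, the values of a Lie polynomial whose variables run through T-ideals span a T-ideal. The centralizer of a T-ideal is also a T-ideal, as one sees by renaming variables. Thus:

**(P)** *In a prime algebra, every nonzero T-ideal has zero centralizer.*

In Lemmas 3.1–3.4, $L$ is prime. We often write $x$ for $\operatorname{ad}x$, so that associative polynomials act as operators. Let $*$ be the anti-automorphism of the free associative algebra that sends each variable to its negative.

**Lemma 3.1.** *There are nonzero T-ideals $N\subseteq M$ and an associative polynomial $s=s^*$ without constant term such that, as operators on $N$, the values of $s$ on $M$ commute with $M$ and are not all zero.*

**Proof.** For a nonzero T-ideal $M$, let $d(M)$ be the largest degree in one variable of a multihomogeneous Lie polynomial that is not an identity of $M$. By (A), $d(M)\le6$. Choose $M$ with $d=d(M)$ minimal. Variables will range over $M$.

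The values of all polynomials $H(z)$ homogeneous of degree $d$ in $z$ span a nonzero T-ideal $I\subseteq M$, and $d(I)=d$. We suppress the other variables, and write $\partial H(z;t)$ for the derivative in the direction $t$.

*Step 1: two identities.* Let $Q(x,t)$ have degree $d$ in $x$ and be linear in $t$. Then $Q(x,x)=0$. Linearizing gives the *exchange rule*: $-Q(x,t)$ is the sum of the $d$ expressions obtained by interchanging $t$ with one occurrence of $x$.

Next let $G(x)$ and $H(z)$ have degree $d$, and let $A$ be an associative polynomial in other variables. Consider the derivations $z\mapsto Ax$ and $x\mapsto z$ of the free Lie algebra. Both preserve the identities of $M$, and both send $[G(x),H(z)]$ to an identity of $M$. Applying their commutator gives
$$[\partial G(x;Ax),H(z)]=[G(x),\partial H(z;Az)].\tag{1}$$

*Step 2: a central polynomial.* Call an associative polynomial *negligible* if its values annihilate some nonzero T-ideal. These polynomials form a two-sided ideal. If there is a non-negligible $r$ with $r^*$ negligible, fix one. Otherwise the negligible polynomials are stable under $*$, and we put $r=1$.

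Choose $G_1(x)$ and $G_2(y)$ of degree $d$ that are not identities of $I$. With disjoint sets of variables, put
$$G(x,y)=[G_1(x),rG_2(y)].$$
By primeness, $G$ does not vanish identically for $y\in I$. So there is a sum $v=\sum_jH_j(z_j)$, in new variables and with $H_j$ of degree $d$ in $z_j$, such that $G(x,v)$ is not an identity of $M$.

Define associative polynomials $E$, $A$ and $g$ by
$$E(y)z=[\partial G_1(x;z),rG_2(y)],\qquad A(y,t)=\partial E(y;t),\qquad gt=\sum_j\partial H_j(z_j;A(v,t)z_j).$$
The variable $t$ occurs only inside $r\,\partial G_2(v;t)$. Hence $g$ lies in the two-sided ideal generated by $r$. It has no constant term.

For any $H(z)$ of degree $d$, identity (1) and the exchange rule in $y$ give
$$[gt,H(z)]=[v,\partial H(z;A(v,t)z)]=-[t,\partial H(z;E(v)z)].\tag{2}$$
Apply (2) to $H$ and to $[u,H]$. The Jacobi identity yields $[g[u,t],H]=[[u,gt],H]$. By (P), $g[u,t]=[u,gt]$ for $u,t\in M$.

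Now put $t=x$ in (2), and use the exchange rule first in $x$ and then in $z$:
$$[gx,H(z)]=[z,\partial H(z;G(x,v))]=-[G(x,v),H(z)].$$
Thus $gx=-G(x,v)$, and $g$ is nonzero on $M$. It annihilates no nonzero T-ideal $N\subseteq M$, since $[gM,N]=[M,gN]$.

*Step 3: symmetry.* By the choice of $r$, the polynomial $g^*u-ug^*$ is negligible. So the values of $g^*$ commute with $M$ on some nonzero T-ideal $N\subseteq M$. If $g+g^*$ is nonzero on $N$, take it for $s$. Otherwise take $s=gg_1+(gg_1)^*$, where $g_1$ is a copy of $g$ in new variables. On $N$ this is $2gg_1\ne0$. ∎

**Lemma 3.2.** *Some nonzero T-ideal of $L$ is a 3-Engel algebra.*

**Proof.** Keep the notation of Lemma 3.1. By Lemma 2.1(i) and $s=s^*$, each value of $s$ has the form $\sum u_i^2$ with $u_i\in M$. Fix such a value, again called $s$. For operators $T$ on $N$ put $\Theta(T)=\sum u_iTu_i$. Let $x,y\in N$.

The element $\sum[u_i,[u_i,y]]$ acts on $N$ as $sy$. Hence $2sy-2\Theta(y)=sy$, that is, $\Theta(y)=sy/2$. Sum the identities
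$$u^2x^2+x^2u^2+xu^2x+uxux+xuxu+ux^2u=0,$$
$$(ux^3+xux^2+x^2ux+x^3u)u=0$$
over $u=u_i$. In characteristic 5 this gives $\Theta(x^2)=sx^2$ and $\Theta(x^3)=0$.

We thus know $\Theta$ on the spans of first, second and third powers. Using $\sigma_3=0$, decompose
$$a=\frac{\sigma_1+(a-b)}2,\qquad a^2=\frac{\sigma_2}3+\frac{\sigma_1(a-b)}2+\frac{(a-b)^2}6,\qquad a^3=\frac{\sigma_2(a-b)}2+\frac{\sigma_1(a-b)^2}4 .$$
Here $\sigma_j(a-b)^i$ lies in the span of $(j+1)$-th powers of elements of $N$. It follows that
$$\Theta(a)=s(2a+4b),\qquad\Theta(a^2)=s(a^2-ab),\qquad\Theta(a^3)=3s(a^3+b^3).$$
Summing $(ux^3+xux^2+x^2ux+x^3u)yu=0$ now gives $s(3a^3+a^2b+b^3)=0$. The mirror calculation gives $s(3b^3+ab^2+a^3)=0$. Adding these and using $\sigma_3=0$, we obtain $s(a^3+b^3)=0$.

So $sx^3$ anticommutes with every element of $N$. It therefore both commutes and anticommutes with $[N,N]$, and so annihilates $N^3=[N,[N,N]]$. This holds for all values of $s$. Hence $x^3N^3$ centralizes the nonzero T-ideal spanned by $sN$, and $x^3N^3=0$ by (P). The T-ideal $N^3$ is as required. ∎

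Let $N$ be any nonzero T-ideal that is 3-Engel. Linearizing $y^3z=0$ in $y$, and reading the result as an operator on the new variable, gives $3a^2-3ab+b^2=0$. Together with $\sigma_2=0$ this gives $a^2=b^2$. Thus the operators
$$q(y)=y^2,\qquad \kappa(y,z)=(yz+zy)/2\qquad(y,z\in N)$$
lie in the centroid of $N$. They generate a commutative algebra $B$, on which every derivation $D$ of $N$ acts by $D(b)=[D,b]$.

The $q(y)$ are not all zero, because 2-Engel algebras are nilpotent. An element of $N$ killed by all of them centralizes the T-ideal spanned by the $q(y)N$, and so is zero. We may therefore *cancel* a factor $q(y)$ when $y$ is arbitrary.

In every Lie algebra of characteristic 5 one has the identities of elements
$$q(y)z=-2\kappa(y,z)y,\qquad [[y,y'],z]=2\kappa(y,z)y'+\kappa(y,y')z.$$
Apply $D$ to the first, and put $y'=Dy$ in the second. Since $2\kappa(y,Dy)=D(q(y))$, we get
$$q(y)Dz+[[y,Dy],z]\in D(B)N.\tag{3}$$
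Let $\Lambda$ be the Lie algebra of derivations of $N$ that commute with $B$. By (3), $q(y)\Lambda\subseteq\operatorname{ad}N$. Multiplying by independent factors $q(y_i)$ and cancelling, we see that $\lambda^3=0$ and $[\lambda^2,\Lambda]=0$ for $\lambda\in\Lambda$. In particular $\Lambda$ is 3-Engel.

**Lemma 3.3.** *For $X\in L$ and $b,c\in B$ we have $X(b)X(c)=0$ and $X(X(b))=0$. Moreover, $L^3$ is 3-Engel.*

**Proof.** Let a prime denote commutation with $X$, and put $q=q(y)$. The component of $(X+y)^4=0$ of degree 2 in $y$ reads
$$6qX^2+4(q'+yy')X+q''+yy''+(yy')'=0.$$
Commuting with $b$ gives
$$q(2b'X+b'')+4(q'+yy')b'=0.$$
Commuting with $c$ then gives $qb'c'=0$, so $b'c'=0$. As $2yy'=q'+[y,y']$, the last display becomes
$$qb''=-2qb'X-2b'[y,y'].$$
The left side is in the centroid and the right side is a derivation. Such an operator annihilates $[N,N]$, and is zero by (P). Hence $b''=0$.

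Elements of $L$ therefore anticommute in their action on $B$. Applied to $[X,Y]$ and $Z$, this shows that every product of three of them acts as zero. By (P), $L^3$ embeds in $\Lambda$. ∎

From now on we take $N=M=L^3$, and all operators act on $M$.

**Lemma 3.4.** (i) *We have $w(X,Y)\in\Lambda$ for $X,Y\in L$.*

(ii) *Every left-normed bracket of 19 operators, each of the form $X$ or $w(X,Y)$, equals $\operatorname{ad}m$ for some $m\in M$. Here $m$ is given by a Lie polynomial in the arguments that does not depend on $L$.*

**Proof.** (i) Put $\mathfrak a=X(B)$. Its elements commute with $X$, and $\mathfrak a^2=0$. On $M/\mathfrak aM$, the operator $X$ commutes with $B$, and $q(y)X$ is inner by (3). So, for $q_i=q(y_i)$, the operator $q_1q_2q_3X^3$ vanishes on this quotient and $q_1q_2X^2$ lies in its centroid. Multiplying by $a\in\mathfrak a$ and cancelling gives
$$aX^3=0,\qquad a[X^2y,z]=a[y,X^2z].$$
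For $c=q_1q_2q_3$ we have $cX^3y\in\mathfrak aM$. Therefore
$$c[X^3y,X^2z]=[X^2cX^3y,z]=[(cX^5+2X(c)X^4)y,z]=0.$$
Thus $[X^3y,X^2z]=0$, and the Leibniz rule shows that $e^X$ is an automorphism of $M$. Since $\mathfrak aX^3=0$, we also have $e^Xbe^{-X}=b+X(b)$.

Differentiate these two statements in the direction $Y$. We find that $\omega(X,Y)$ is a derivation, and that $[\omega(X,Y),b]$ has degree at most 1 in $X$. By Lemma 2.2, the component of $\omega$ of degree 4 in $X$ is $w(X,Y)/12$. This proves (i).

(ii) Let $B_0$ be the last nonzero one of the spaces spanned by the $q(y)$, by the $X(q(y))$, and by the $Y(X(q(y)))$. Its elements commute with $L$ and $\Lambda$, and lie in the span of the $q(y)$. The maps
$$\Lambda\to\operatorname{ad}M\cong M,\qquad\lambda\mapsto c\lambda\qquad(c\in B_0)$$
are equivariant for $L$ and $\Lambda$. They are jointly injective by (P). Hence, on $\Lambda$,
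$$(\operatorname{ad}X)^4=0,\qquad\operatorname{ad}w(X,Y)=(\operatorname{ad}X)^2(\operatorname{ad}Y)(\operatorname{ad}X)^2.$$
The bracket of the first three entries lies in $\Lambda$. The other entries act on it as a product of at least 16 elements of $L$. As $L/M$ is metabelian, Lemma 2.1(ii) rewrites the result as a sum of terms $[\operatorname{ad}m,\lambda]=-\operatorname{ad}(\lambda m)$, with $m\in M$ and $\lambda\in\Lambda$. This rewriting can be done in the free algebra, so it is independent of $L$. ∎

Now let $L$ be any 4-Engel algebra over $k$, and $M=L^3$. Write $\bar L,\bar M$ for the images in $\operatorname{End}M$. Let $\mathfrak u$ be the Lie algebra generated by $\bar M$ and all $w(X,Y)$; it is normalized by $\bar L$. We call $L$ *tame* if
$$[\mathfrak u,\bar M]\subseteq\bar M,\qquad(\bar L+\mathfrak u)/\bar M\text{ has class at most }18,\qquad u^3=0\text{ for all }u\in\mathfrak u .$$

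**Proposition 3.5.** *Every 4-Engel Lie algebra over $k$ has a verbal ideal of bounded derived length with tame quotient.*

**Proof.** Consider the following finitely many identities:

- $w(X,Y)$ is a derivation of $M$;
- the formulas of Lemma 3.4(ii) hold;
- the symmetrized product of any three operators vanishes, provided each lies in $\bar M$ or is a bracket of at most 18 operators $w(X,Y)$.

They imply tameness, and we have shown that they hold in every prime algebra. Let $S$ be the T-ideal of $\mathfrak F$ that they generate. Each derived term $S^{(j)}$ is spanned by the values of finitely many polynomials, so is finitely generated as a T-ideal.

If no $S^{(j)}$ is zero, Zorn's lemma gives a T-ideal $P$ maximal among those containing no $S^{(j)}$. Any two larger T-ideals contain some $S^{(j)}$, so their bracket contains $S^{(j+1)}$. Hence $\mathfrak F/P$ is prime and $S\subseteq P$, a contradiction. ∎

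## 4. Multilinear groups and soluble curves

Fix $m$. We call a Lie ring $\mathfrak a$ *multilinear* if it is graded by the nonempty subsets $S$ of $\{1,\dots,m\}$, where $[\mathfrak a_S,\mathfrak a_T]$ lies in $\mathfrak a_{S\cup T}$ and is zero when $S$ meets $T$. The *degree* of $\mathfrak a_S$ is $|S|$.

Let $\Gamma(\mathfrak a)$ be the group generated by symbols $1+y$, for homogeneous $y$, subject to
$$(1+y)(1+y')=1+(y+y')\quad(y,y'\in\mathfrak a_S),\qquad[1+y,1+z]=1+[y,z].$$
Order the subsets so that their sizes do not decrease. Collection puts every element in the form $\prod_S(1+y_S)$, and this form is unique. Uniqueness is clear when $\mathfrak a$ lies in an associative ring graded in the same way. It follows in general by writing $\mathfrak a$ as a quotient of a free multilinear Lie ring.

For a graded ideal $\mathfrak j$, the kernel of $\Gamma(\mathfrak a)\to\Gamma(\mathfrak a/\mathfrak j)$ is $\Gamma(\mathfrak j)$. Its derived length is at most that of $\mathfrak j$.

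**Proposition 4.1.** *Let $L$ be a multilinear 4-Engel algebra over $k$, generated by elements $x_i\in L_{\{i\}}$. There are elements $\gamma(t)\in\Gamma(L)$, $t\in k$, with components $tx_1,\dots,tx_m$ in degree 1, that generate a soluble group of bounded derived length.*

**Proof.** We may factor out graded ideals of bounded derived length, and afterwards lift $\gamma(t)$ componentwise. So we assume that $L$ is tame. The centralizer of $L^3$ has class at most 3, and we may therefore work in $\bar L$.

Let $\mathfrak h$ be the graded Lie algebra generated by the $x_i$ and by the $w(X,Y)$ with $X,Y$ in their span. Put $\mathfrak v=\mathfrak h\cap\mathfrak u$. This is an ideal with no components of degree 1, and $\mathfrak h=\bar L+\mathfrak v$. The generators of $\mathfrak h$ have degree at most 5, so the components of $\mathfrak v$ of degree greater than 90 lie in $\bar M$.

Operators involving a given index form an associative ideal of square zero. If $y$ belongs to such an ideal, then
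$$e^{x+y}=e^x(1+\omega(x,y)).\tag{4}$$
On $\mathfrak v$ we have $u^3=0$, so $w$ vanishes there. By Lemma 2.2, for $x\in\mathfrak v$ the map $y\mapsto\omega(x,y)$ permutes the part of $\mathfrak v$ involving a given index. Induction on $m$, using (4), gives $\Gamma(\mathfrak v)=\{e^u:u\in\mathfrak v\}$.

Put $X=x_1+\dots+x_m$. Adding one $x_i$ at a time in (4) shows that
$$e^X\in\Gamma(\mathfrak h)=\Gamma(\bar L)\Gamma(\mathfrak v).$$
Write $e^X=he^u$ with $h\in\Gamma(\bar L)$ and $u=\sum u_j\in\mathfrak v$, where $u_j$ has degree $j$. Put $\bar u=\sum_{j\le90}u_j$. Then $e^ue^{-\bar u}$ has no components of degree at most 90, so it lies in $\Gamma(\bar M)$. Hence $e^Xe^{-\bar u}\in\Gamma(\bar L)$. Multiplying degree $j$ by $t^j$ gives
$$\gamma(t)=e^{tX}\exp\Big(-\sum_{j\le90}t^ju_j\Big)\in\Gamma(\bar L).$$

The coefficients of the polynomials $e^{tX}u_je^{-tX}$, $j\le90$, are boundedly many elements of $\mathfrak v$. They generate a Lie algebra $\mathfrak n$ normalized by every $e^{tX}$. It is 4-Engel because $u^3=0$, so it has bounded class by (A). By Lemma 2.1(ii), it generates an associative algebra of bounded nilpotency index. Thus $\exp\mathfrak n$ generates a group of bounded class. All $\gamma(t)$ lie in its extension by the abelian group $\{e^{tX}\}$. ∎

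## 5. Fifth powers in 5-groups

Let $F_n$ be the free pro-5 product of $\langle\varphi\rangle\cong C_5$ and the free pro-5 group on $x_1,\dots,x_n$. Subgroups of pro-5 groups are taken closed, and homomorphisms continuous. The normal closure $N_n$ of the $x_i$ is free on the elements $x_i^{\varphi^j}$. Let $\alpha_i:N_n\to\mathbb F_5$ be the exponent sum of $x_i$. Put
$$\rho(h)=(\varphi h)^5\qquad(h\in N_n),$$
and let $W_n$ be the normal closure of all $\rho(h)$ in $F_n$.

Let $\pi_i$ be the endomorphism that kills $x_i$ and fixes the other generators. Let $\beta$ be the composite of the maps $g\mapsto g\,\pi_i(g)^{-1}$. Each $\pi_i$ kills $\beta(g)$, so the expansion of $\beta(g)$ in basic commutators contains only commutators involving every index. We put
$$b_j=\beta\big((\varphi x_1\cdots x_j)^5\big).$$

**Lemma 5.1.** (i) *In $F_n/W_n$, the normal closure of each $x_i$ has class at most 6.*

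(ii) *Let $V$ be the normal subgroup generated by the fifth powers of all commutators in $\varphi,x_1,\dots,x_n$, including the generators themselves, and by the commutators in which some $x_i$ is repeated. In $F_n/W_nV$, the normal closure of $\varphi$ has class at most 6.*

**Proof.** We may treat $\varphi$ as a free generator, since $\varphi^5=\rho(1)$. In the Magnus algebra over $\mathbb F_5$, the leading term of $(\varphi x_1\cdots x_j)^5-1$ is $(\varphi+x_1+\dots+x_j)^5$, where each letter now denotes its Magnus variable.

It follows that, in the expansion of $b_j$ for $j\le5$, commutators of length less than 5 have exponents divisible by 5. Those of length 5 that are linear in each $x_i$ contribute, modulo 5, a nonzero multiple of
$$\langle x_1,\dots,x_j,\varphi,\dots,\varphi\rangle .$$
Here the brackets denote the sum of the products of the five entries in all orders. In characteristic 5 this is the linearized 4-Engel polynomial.

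Give $\varphi$ weight 1 and each $x_i$ weight 2. Let $P$ be the seventh term of the lower central series of the normal closure in question. It is generated by the commutators containing the chosen generator at least seven times. Let $c$ be one of them, of weight $e$, and let $P_{>e}$ be the part of $P$ of greater weight.

By (A), the leading term of $c$ is, modulo 5, a combination of elements $\langle u_1,\dots,u_j,\varphi,\dots,\varphi\rangle$ of the same multidegree. Here the $u_r$ are commutators involving some $x_i$. Such an element is accounted for by a power of $b_j(\varphi,u_1,\dots,u_j)\in W_n$. The other factors of $b_j$ are fifth powers or have weight greater than $e$, since each $u_r$ has weight at least 2.

In case (i), all these factors lie in $P$, as they involve every $u_r$. Hence $c\in(W_n\cap P)P^5P_{>e}$. Iteration gives $P=(W_n\cap P)P^5$, so $P\subseteq W_n$.

In case (ii), the factors of length less than 5 and those with a repeated $u_r$ lie in $V$. The others lie in $P$. Hence $c\in W_nVP_{>e}$, and $P\subseteq W_nV$. ∎

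Let $\mathfrak L$ be the free Lie ring over $\mathbb Z_5$ on the symbols $x_i^{\varphi^j}$, $i\le m$, modulo the monomials with a repeated index $i$. Then $\Gamma(\mathfrak L)$ is a quotient of $N_m$. The kernel consists of the elements whose expansion contains only basic commutators with a repeated index. Let $\bar W$ be the image of $W_m$.

**Proposition 5.2.** *There is an $s\ge1$ such that, for $m=5^s-1$, no $F_m$-invariant homomorphism $\lambda:\bar W\to\mathbb F_5$ satisfies $\lambda\rho=\alpha_1\cdots\alpha_m$.*

**Proof.** Suppose that $\lambda$ exists for some $m$.

*Step 1: extending scalars.* The normal subgroup $\bar W$ is stable under all $\pi_i$. These maps allow us to split off the factors of a normal form one at a time. So $\bar W=\Gamma(\mathfrak w)$ for a graded $\varphi$-invariant ideal $\mathfrak w$. Since $\lambda\pi_i=0$, we likewise have $\ker\lambda=\Gamma(\mathfrak k)$. The quotient $\mathfrak w/\mathfrak k$ is generated by an element $z$ of order 5 and degree $m$. In $\Gamma(\mathfrak L/\mathfrak k)$,
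$$\rho(h)=1+\alpha_1(h)\cdots\alpha_m(h)z.\tag{5}$$

Write $h=\prod(1+y_S)$. Collection expresses the $T$-component of $\rho(h)$ as a sum over the partitions of $T$. The term belonging to $\{S_1,\dots,S_r\}$ is an integral Lie polynomial in the $\varphi^jy_{S_i}$, linear in each $y_{S_i}$. It can be isolated by setting the other $y_S$ equal to zero. So (5) is a family of multilinear identities, and it survives extension of scalars.

Let $K$ be the ring of Witt vectors of $k$, and put $\tilde{\mathfrak L}=(\mathfrak L/\mathfrak k)\otimes_{\mathbb Z_5}K$. Then (5) holds in $\Gamma(\tilde{\mathfrak L})$, with $\alpha_i(h)\in k$. By flatness, $Kz\cong k$.

*Step 2: a soluble ideal.* Put $\mathfrak L'=\mathfrak L/\mathfrak w$. There $1+\varphi+\dots+\varphi^4=0$. By (D), $\mathfrak L'\otimes\mathbb Q$ has class less than an absolute constant $h_0$. In the case of $h_0$ variables, the top component of $\mathfrak L'$ is therefore killed by some power $5^e$. By substitution, $5^e$ kills every bracket of length $h_0$ for every $m$. Hence $5\mathfrak L'$ has bounded class.

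Let $\mathfrak j$ be the ideal generated by $5\mathfrak L'$ and $(\varphi-1)\mathfrak L'$. By Lemma 5.1(ii), $\mathfrak j/5\mathfrak L'$ has class at most 6. The relation $b_5=1$ shows that $\mathfrak L'/\mathfrak j$ is 4-Engel. Thus $L=(\mathfrak L'/\mathfrak j)\otimes k$ satisfies the hypotheses of Proposition 4.1. It is the quotient of $\tilde{\mathfrak L}$ by an ideal of bounded derived length, and $\varphi$ acts trivially on it.

*Step 3: the contradiction.* Let $C\le\Gamma(\tilde{\mathfrak L})$ be the preimage of the group generated by the $\gamma(t)$. It is $\varphi$-invariant and has bounded derived length. By (5), $\varphi$ is splitting on $C/(1+Kz)$. So (B) shows that $C$ has class less than some $s$ independent of $m$.

Given $t_1,\dots,t_s\in k$, lift $\gamma(t_j)$ to $h_j\in C$ with $\alpha_i(h_j)=t_j$ for all $i$. Since $b_s$ lies in the $s$-th term of the lower central series of $N_s$, we have $b_s(\varphi,h_1,\dots,h_s)=1$. By (5), this says that
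$$\sum_{J\subseteq\{1,\dots,s\}}(-1)^{s-|J|}\Big(\sum_{j\in J}t_j\Big)^m=0 .$$
For $m=5^s-1$, however, the monomial $\prod_j t_j^{4\cdot5^{j-1}}$ has coefficient 1 in this polynomial. As $k$ is infinite, this is a contradiction. ∎

Fix this $m$ and put $n=m/4$.

**Lemma 5.3.** *No $F_n$-invariant homomorphism $\lambda:W_n\to\mathbb F_5$ satisfies $\lambda\rho=(\alpha_1\cdots\alpha_n)^4$.*

**Proof.** Suppose that $\lambda$ exists. In $F_n/\ker\lambda$, let $Z$ be the image of $W_n$, which is central. Let $U_i$ be the normal closure of $x_i$, and put $D_i=\gamma_5(U_i)$. Lemma 5.1(i) gives $\gamma_8(U_i)=1$.

Let $\zeta\in\mathbb Z_5$ be a primitive fourth root of unity. Let $\tau_i$ send $x_i$ to $x_i^\zeta$ and fix the other generators. It preserves $\lambda$, so it acts on $F_n/\ker\lambda$ and fixes $Z$. On $\gamma_r(U_i)/\gamma_{r+1}(U_i)$ it acts as the power $\zeta^r$, and $\zeta^r\not\equiv1\pmod5$ for $r=5,6,7$. Thus $\tau_i$ has no nontrivial fixed point on any invariant section of $D_i$. Consequently
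$$Z\cap D_1\cdots D_n=1.\tag{6}$$

Divide the $m$ variables into $n$ blocks of four. Let $\psi:F_m\to F_n$ fix $\varphi$ and send the variables of the $i$-th block to $x_i$. On $W_m$, the map $\lambda'=\lambda\psi\beta$ is an alternating sum of invariant homomorphisms, hence is one itself. The operation $\beta$ retains just the monomials involving all variables, so
$$\lambda'\rho=24^n\alpha_1\cdots\alpha_m .$$

Suppose that $u\in W_m$ has trivial image in $\Gamma(\mathfrak L)$. Every basic commutator occurring in $\beta(u)$ then involves all indices and repeats one. It has at least five entries from some block, so $\psi$ sends it into some $D_i$. By (6), $\lambda'(u)=0$. Hence $\lambda'$ factors through $\bar W$, contrary to Proposition 5.2. ∎

**Theorem 5.4.** *Let $G$ be a finite 5-group, $N$ a normal subgroup, and $g\in G$. Let $\alpha:N\to\mathbb F_5^n$ be a surjective $G$-invariant homomorphism. If $(gh)^5=1$ whenever $\alpha(h)\ne0$, then $(gh)^5=1$ for all $h\in N$.*

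**Proof.** Suppose not. All $(gh)^5$ are congruent modulo $\ker\alpha$, so they lie in $\ker\alpha$. Passing to a quotient, we may assume that they generate a central subgroup $Z\cong\mathbb F_5$. The function $f(h)=(gh)^5$ is then nonzero and supported in $\ker\alpha$.

Let $Q$ be a normal subgroup with $Z\le Q\le\ker\alpha$ such that $f$ is constant on its cosets. Choose all these data with $|\ker\alpha:Q|$ minimal. We claim that $Q=\ker\alpha$.

Otherwise, take $c\in\ker\alpha$ central of order 5 modulo $Q$. The function $f(hc)-f(h)$ is again a fifth power map of the same kind, provided it is nonzero. To see this, take
$$G_1=\{(a,b)\in G^2:ab^{-1}\in\langle c\rangle Q\},\qquad N_1=\{(a,b)\in N^2:ab^{-1}\in Q\},\qquad g_1=(gc,g),$$
and factor out the diagonal of $Z^2$. With $Q_1$ the image of $Q^2$, the quotient $N/Q$ and the action on it are unchanged. After at most four such steps we reach a nonzero $c$-invariant function. This contradicts minimality.

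So we may take $f$ to be the indicator function of $\ker\alpha$. For $v\in(\mathbb F_5^\times)^n$, choose $h_v\in N$ with $\alpha(h_v)=-v$. Map $F_n$ to $G$ by sending $\varphi$ to $gh_v$ and the $x_i$ to preimages of the standard basis. The restriction to $W_n$ is an invariant homomorphism $\lambda_v$, and $\lambda_v\rho$ is the indicator function of $\{\alpha=v\}$. The sum of all $\lambda_v$ contradicts Lemma 5.3. ∎

**Corollary 5.5.** *Theorem 1.1 holds for finite 5-groups.*

**Proof.** In the free pro-5 group on $\varphi,x_1,\dots,x_n$, impose the relations $(\varphi h)^5=1$ for all ordinary words $h$ in the conjugates of the $x_i$ with $\alpha(h)\neq0$. Theorem 5.4, applied to sufficiently large finite quotients, shows that the resulting group is $F_n/W_n$.

By Lemma 5.1(i), this group is finitely generated and nilpotent-by-finite, so it is finitely presented as a pro-5 group. Hence finitely many of the relations suffice. Thus there are words $h_1,\dots,h_J$ as above such that, in every finite 5-group,
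$$(\varphi h_1)^5=\dots=(\varphi h_J)^5=1\quad\Longrightarrow\quad\varphi^5=1 .$$

Suppose that the solutions have density greater than $1-1/J$ in $gN$. Fix $\varphi\in gN$, and choose the $x_i$ independently and uniformly in $N$. If $\alpha_i(h_j)\ne0$, then $x_i\mapsto h_j$ is a bijection of $N$ for fixed values of the other variables, by induction along a chief series of $G$. So each $h_j$ is uniform in $N$. With positive probability all $J$ relations hold, and therefore $\varphi^5=1$. ∎

## 6. From 5-groups to compact groups

Choose $0<\varepsilon\le\min(1/J,1/10)$ so small that, for every nonabelian finite simple group $S$, the solutions of $x^5=1$ have density at most $1-\varepsilon$ in each coset of $S$ in $\operatorname{Aut}S$. This is possible by (C) and (E).

**Proposition 6.1.** *With this $\varepsilon$, Theorem 1.1 holds for finite groups.*

**Proof.** Take a counterexample with $|G|$ minimal. We may assume that $g^5=1$ and $G=N\langle g\rangle$. Let $V\le N$ be a minimal normal subgroup of $G$. Densities do not decrease in quotients, so $x^5\in V$ for all $x\in gN$. Hence $V$ is the only minimal normal subgroup inside $N$. By (C), $N/V$ is nilpotent.

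Suppose that $V$ is nonabelian. Some coset $xV$, with $x^5=1$, has density greater than $1-\varepsilon$. If $x$ moves a simple factor $S$ of $V$, the density is at most $1/|S|$. If $x$ normalizes $S$, projection to $\operatorname{Aut}S$ contradicts the choice of $\varepsilon$. So $V$ is an elementary abelian $q$-group.

Suppose that $N$ centralizes $V$. Then $N$ is nilpotent, hence a $q$-group. Corollary 5.5 excludes $q=5$. For $q\neq5$, the solutions in $gN$ form one $N$-conjugacy class. Their density $1/|C_N(g)|$ is either 1 or at most $1/2$, which is impossible.

There is therefore a minimal normal subgroup $A$ of $G/C_N(V)$ inside $N/C_N(V)$. It is an elementary abelian $r$-group centralized by $N$. It has no nonzero fixed vector in $V$, so $r\ne q$.

Call $x\in gN$ *bad* if $1+x+\dots+x^4$ is nonzero on $V$. For bad $x$, at most half of $xV$ consists of solutions. So the bad elements have density less than $2\varepsilon\le1/5$.

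If $r\ne5$, each $x\in gN$ acts on $A$ without nontrivial fixed points. It then permutes the weight spaces of $A$ on $V\otimes\overline{\mathbb F}_q$ in orbits of length 5. Hence every $x$ is bad.

If $r=5$, then $A$ is central of order 5. A common eigenvector of $x$ and $A$ is fixed by one of the five elements of $xA$. Hence at least a fifth of the elements are bad. Both cases are contradictory. ∎

**Proof of Theorem 1.1.** A compact group is a projective limit of compact Lie groups, so we may assume that $G$ is a Lie group. The fifth power map is analytic. Each component therefore lies in $X(G)$ or meets it in a null set, and more than a fraction $1-\varepsilon$ of the components of $gN$ lie in $X(G)$.

Let $xG_0$ be one of them. Differentiation gives $\sum_{j=0}^4(\operatorname{Ad}x)^j=0$. By (D) the Lie algebra is nilpotent, so $G_0$ is a torus.

There is a finite subgroup $E$ with $G=G_0E$ [8, Theorem 6.10]. The finite groups $\{t\in G_0:t^r=1\}E$, $r\ge1$, have dense union. Each of them meets all components in sets of equal size. By Proposition 6.1, their intersections with $gN$ lie in $X(G)$. Since $X(G)$ is closed, $gN\subseteq X(G)$. ∎

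**Proof of Theorem 1.2.** Put $X'=\{x:xG_0\subseteq X(G)\}$. If $X(G)$ has positive measure in a coset $xG_0$, analyticity in each Lie quotient shows that $x\in X'$. By Fubini's theorem, $X(G)\setminus X'$ is null.

Let $U$ be the union of all cosets of open normal subgroups that lie in $X(G)$, and put $Y=X'\setminus U$. Then $Y$ is closed and $YG_0=Y$. So $Y$ is the intersection of the sets $YN$, where $N$ runs through the open normal subgroups.

If $\mu(Y)>0$, regularity gives an $N$ with $\mu(Y)>(1-\varepsilon)\mu(YN)$. Then $Y$ has density greater than $1-\varepsilon$ in some coset $yN$ with $y\in Y$. Theorem 1.1 gives $yN\subseteq U$, a contradiction. Hence $X(G)\setminus U$ is null, and the equivalences follow. ∎

**Proof of Theorem 1.3.** By Theorem 1.1, at least $\varepsilon|G|$ elements satisfy $x^5\ne1$. All of them lie in $H_5(G)$. ∎

## 7. Examples

**Example 7.1.** Let $\xi$ be a primitive fifth root of unity, and let $G=(\mathbb Z[\xi]\otimes\mathbb R/\mathbb Z)\rtimes\langle\xi\rangle$. Then $X(G)$ consists of the four nonidentity components and $5^4$ points of the torus. So the null set in Theorem 1.2 cannot be omitted. Also $\mu(X(G))=4/5$, although no open subgroup has finite exponent.

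**Example 7.2.** Finite groups of exponent 5 have unbounded derived length [3]. A suitable product of them satisfies $X(G)=G$ and has no open soluble subgroup. The coset in Theorem 1.2 therefore cannot be replaced by an open abelian subgroup of the kind found in [9].

**Example 7.3.** There are finite 5-groups in which $H_5(G)$ is nontrivial and has index 25 [21, 13]. Hence every admissible $\varepsilon$ is at most $1/25$.

## 8. History and background

Lévai and Pyber [17] treated commuting pairs and involutions in profinite groups. Their conjecture on $x^n=1$ is Problem 14.53 of the Kourovka Notebook. Hofmann and Russo [9] dealt with commuting pairs in all compact groups.

Abdollahi and Soleimani Malekan [1] proved the conjecture for $n=3$. They also showed that it is equivalent to a gap on cosets in finite groups, and reduced it to soluble groups for odd $n$. The density argument in Section 6 and the use of (E) follow their approach.

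For finite groups, Laffey [15] obtained the gap for $x^3$, and the gap for $x^p$ in groups that are not $p$-groups. Mann and Martínez [18] obtained a gap for $x^n$ that depends on the number of generators. The gap problem for general words is discussed in [2]. Yankovskiy [22] recently showed that there is no gap when $n$ is not squarefree; by [1], the Lévai–Pyber conjecture fails for those $n$. He lists the squarefree case as open beyond $n=2,3$.

Wall [21] disproved the conjecture of Hughes that a nontrivial $H_p(G)$ has index at most $p$; further examples are in [13, 5]. Khukhro bounded the index in terms of $p$ and the number of generators [14, Chapter 7]. The existence of a bound depending only on $p$ is recorded in [1] as open for every $p\ge5$.

Several of our tools have earlier sources. Identity (1) is an analogue, for repeated variables, of the trace identities that Razmyslov [19] and Zubrilin [23] derived from alternating variables. The elementary identities of 3-Engel algebras are due to Higgins [6]. Multilinear relations in groups of prime exponent were studied by Wall and Vaughan-Lee; see [20]. Lemma 2.2 is a truncated form of the usual formula for the derivative of the exponential.

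The prime 5 is essential in two places. The calculations of Section 3 are specific to it, and Lemma 5.3 uses the numerical bound in (A). A proof for larger primes would need replacements for both.

## Literature

[1] Abdollahi, A., and M. Soleimani Malekan, Profinite groups with many elements of bounded order, arXiv:2012.13886.

[2] Amir, G., G. Blachar, M. Gerasimova, and G. Kozma, Probabilistic laws on infinite groups, arXiv:2304.09144.

[3] Bachmuth, S., H. Y. Mochizuki, and D. Walkup, A nonsolvable group of exponent 5, *Bull. Amer. Math. Soc.* **76** (1970), 638–640.

[4] Havas, G., M. F. Newman, and M. R. Vaughan-Lee, A nilpotent quotient algorithm for graded Lie rings, *J. Symbolic Comput.* **9** (1990), 653–664.

[5] Havas, G., and M. Vaughan-Lee, On counterexamples to the Hughes conjecture, *J. Algebra* **322** (2009), 791–801.

[6] Higgins, P. J., Lie rings satisfying the Engel condition, *Proc. Cambridge Philos. Soc.* **50** (1954), 8–15.

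[7] Higman, G., Groups and rings having automorphisms without non-trivial fixed elements, *J. London Math. Soc.* **32** (1957), 321–334.

[8] Hofmann, K. H., and S. A. Morris, *The Structure of Compact Groups*, 2nd ed., de Gruyter, Berlin, 2006.

[9] Hofmann, K. H., and F. G. Russo, The probability that $x$ and $y$ commute in a compact group, *Math. Proc. Cambridge Philos. Soc.* **153** (2012), 557–571.

[10] Hughes, D. R., and J. G. Thompson, The $H_p$-problem and the structure of $H_p$-groups, *Pacific J. Math.* **9** (1959), 1097–1101.

[11] Kegel, O. H., Die Nilpotenz der $H_p$-Gruppen, *Math. Z.* **75** (1961), 373–376.

[12] Khukhro, E. I., Nilpotency of solvable groups that admit a splitting automorphism of prime order, *Algebra i Logika* **19** (1980), 118–129.

[13] Khukhro, E. I., On a connection between Hughes' conjecture and relations in finite groups of prime exponent, *Mat. Sb.* **116** (1981), 253–264.

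[14] Khukhro, E. I., *Nilpotent Groups and their Automorphisms*, de Gruyter, Berlin, 1993.

[15] Laffey, T. J., The number of solutions of $x^3=1$ in a 3-group, *Math. Z.* **149** (1976), 43–45; The number of solutions of $x^p=1$ in a finite group, *Math. Proc. Cambridge Philos. Soc.* **80** (1976), 229–231.

[16] Larsen, M., and A. Shalev, Words, Hausdorff dimension and randomly free groups, *Math. Ann.* **371** (2018), 1409–1427.

[17] Lévai, L., and L. Pyber, Profinite groups with many commuting pairs or involutions, *Arch. Math.* **75** (2000), 1–7.

[18] Mann, A., and C. Martínez, The exponent of finite groups, *Arch. Math.* **67** (1996), 8–10.

[19] Razmyslov, Yu. P., *Identities of Algebras and their Representations*, Amer. Math. Soc., Providence, 1994.

[20] Vaughan-Lee, M., *The Restricted Burnside Problem*, 2nd ed., Oxford Univ. Press, 1993.

[21] Wall, G. E., On Hughes' $H_p$-problem, in: *Proc. Internat. Conf. Theory of Groups (Canberra, 1965)*, New York, 1967, 357–362.

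[22] Yankovskiy, V., Absence of probability gaps for non-square-free power equations in finite groups, arXiv:2612.39889.

[23] Zubrilin, K. A., Algebras satisfying Capelli identities, *Sb. Math.* **186** (1995), 359–370.
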